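\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\hphi}{\hat{\phi}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Failure of weak cosmic censorship in high dimensions]{Stable naked singularities and the failure of weak cosmic censorship in high dimensional vacuum spacetimes}
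\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak cosmic censorship conjecture asserts that generic asymptotically flat vacuum initial data develop into a spacetime with a complete future null infinity. We prove that it is false in infinitely many dimensions: there is a nonempty open set of smooth, complete, asymptotically flat vacuum data with one end whose maximal developments have an incomplete future null infinity. The singularity is formed by a Ricci-flat manifold which collapses onto its asymptotic cone in finite time. No symmetry is imposed on the data.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
In $n+1$ dimensions the Schwarzschild solution of the Einstein vacuum equations is
\[
ds^2=-\Big(1-\frac{r_0^{n-2}}{r^{n-2}}\Big)dt^2+\Big(1-\frac{r_0^{n-2}}{r^{n-2}}\Big)^{-1}dr^2+r^2g_{\mathbb S^{n-1}} .
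\]
Its singularity is hidden behind the horizon $r=r_0$, and its exterior is foliated by regular null hypersurfaces which reach null infinity. Le \cite{Le} proved for $n=3$ that a perturbed Schwarzschild exterior has many such foliations. They are the setting of the null Penrose inequality, which Penrose \cite{Pe2} devised as a test of his weak cosmic censorship conjecture \cite{Pe1}. This paper is about the conjecture itself. In the formulation of Christodoulou \cite{Ch3}, it says that the maximal development of generic asymptotically flat data has a complete future null infinity. That is, the incoming null hypersurfaces from larger and larger initial spheres continue for longer and longer after they cross a fixed outgoing null hypersurface.

The word generic is essential. Christodoulou constructed naked singularities for the spherically symmetric scalar field and proved that they are unstable \cite{Ch1,Ch2}; see \cite{Zh} for a stability result in limited regularity, and \cite{Ci} for a proof of censorship in a $2+1$ dimensional model. Vacuum examples are due to An and Zhang \cite{AZ} in higher dimensions, and to Rodnianski and Shlapentokh-Rothman \cite{RS,SR} for $n=3$. These examples are based on self-similarity and have data of limited regularity. In higher dimensions a generic violation has been expected because of the Gregory--Laflamme instability \cite{GL}, on the strength of numerical work \cite{LP,FKT}. We prove that one occurs, by a different mechanism. The precise statement is theorem \ref{thm:main}.
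\begin{quote}
\emph{For infinitely many $n$ there is a nonempty open set of smooth, complete, asymptotically flat vacuum data, on an $n$-manifold with one end, all of whose maximal developments have an incomplete future null infinity.}
\end{quote}
The dimensions are large and we do not compute the first one. The initial manifold is obtained by surgery, and we do not exclude past trapped surfaces in it. The result says nothing about $n=3$.

The mechanism is as follows. Let $(M,g)$ be a complete Ricci-flat manifold which approaches a cone $g_C$ at the rate $r^{-\nu}$. Its rescaling to size $a$ is $g_a=g_C+a^\nu r^{-\nu}h_0+\cdots$. A small incoming gravitational wave can drive the coefficient $a^\nu$ through zero at nonzero speed. This suggests a spacetime close to
\[
-dt^2+g_{a(t)},\qquad a(t)=(-\eps t)^{1/\nu},\quad t<0 .
\]
If $\nu<1$, then $a\ll|t|$. Light crosses the core many times while $a$ halves, so the core stays in equilibrium and shrinks to a point. A transversal zero survives perturbation, so the singularity should be stable. The proof has four steps.
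\begin{enumerate}
\item[i.] We construct a linearly stable $(M,g)$ with $\nu\approx0.94$ whose cone has no other slowly decaying mode (section \ref{sec:cone} and the appendices).
\item[ii.] We control the collapse without symmetry, down to arbitrarily small $a$, and continue the solution outside the future of the core (section \ref{sec:collapse}).
\item[iii.] We turn a section of the light cone of the vertex into a sphere by surgery, extend it by a regular null hypersurface, and attach an asymptotically flat end (section \ref{sec:exterior}).
\item[iv.] We show that points of arbitrarily large curvature are seen from far away at a bounded retarded time (section \ref{sec:main}).
\end{enumerate}

Blow-up by concentration of a slowly decaying stationary solution goes back to Herrero and Vel\'azquez \cite{HV}; see \cite{Col} for wave equations and \cite{St} for the Ricci flow. Step i uses the cohomogeneity one methods of \cite{Bo,EW,Chi}, and a relation between Ricci-flat metrics of large dimension and the Ricci flow in the spirit of \cite[section 6]{Per}. Other tools are credited where they are used.

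\section{A Ricci-flat cone and its smoothing}\label{sec:cone}
\noindent
In this section we introduce the manifold which collapses, and collect the estimates for the linearised Einstein operator on it.

\subsection{The cone}
Let $N$ be a large power of two, $p=N/4+1$ and $q=3N/4-2$. Write $\R^N=V\oplus W$ and $W=\R e_0\oplus W'$, with $\dim V=p$ and $\dim W'=q$. Let $\widetilde M$ be the set of pairs $(U,v)$, where $U:W'\to\R^N$ is a linear isometry and $v\perp U(W')$. It is a vector bundle of rank $p+1$ over a Stiefel manifold. The group $G=SO(N)$ acts on it with principal orbit $G/SO(V)$, whose tangent space $\fm$ is the sum of
\[
\fm_1=e_0\wedge V,\qquad \fm_2=e_0\wedge W',\qquad \fm_3=V\wedge W',\qquad \fm_4=\Lambda^2W' .
\]
Put $d_i=\dim\fm_i$ and $n=1+\sum d_i$. With $Q$ denoting minus the Killing form, we consider metrics
\begin{equation}\label{eq:ansatz}
g=d\ell^2+\sum_{i=1}^4x_i(\ell)\,Q|_{\fm_i},\qquad \ell=|v| .
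\end{equation}

We remove unwanted modes by a finite quotient. Let $\Gamma\subset G$ be generated by the tensor products of $I$, $\mat0110$ and $\mat100{-1}$. It is absolutely irreducible and contains $-I$. Its elements other than $\pm I$ have trace zero and square $\pm I$. Let $\Gamma'\subset SO(W')$ be the Heisenberg group modulo the odd number $q/2$, acting on $W'=\mathbb C^{q/2}$. It has odd order and is irreducible over $\R$. The group $\Gamma\times\Gamma'$ acts freely on $\widetilde M$. Indeed $\gamma U=U\gamma'$ implies $\gamma'^4=I$, hence $\gamma'=I$; then $\gamma$ fixes a subspace of dimension $q>N/2$, hence $\gamma=I$. We set
\[
M=\Gamma\backslash\widetilde M/\Gamma',\qquad Y=\Gamma\backslash G/(SO(V)\times\Gamma') .
\]
The manifold $Y$ carries Jensen's Einstein metric \cite{Je}, given by $x_1=x_3=1$ and $x_2=x_4=z$, where $z$ is the larger root of $(N-1)z^2-2(N-2)z+q-1=0$; see \eqref{eq:ricci}. As $N\to\infty$, $z\to3/2$ and the Einstein constant tends to $7/32$. Let $g_C=dr^2+r^2g_Y$ be the corresponding Ricci-flat cone.

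For a Ricci-flat metric we write $\cL=\nabla^*\nabla-2\Ro$, where $\Ro$ is the action of the curvature on symmetric two-tensors. We let $\cL$ act on symmetric two-tensors of spacetime at a fixed time. Here $\Ro$ acts on the spatial components, and norms are taken with $dt^2+g$. A tensor on the cone has \emph{order} $\alpha$ if it is $r^\alpha$ times a radially parallel tensor. The following lemma is proved in appendix \ref{app:spectrum}.

\begin{lemma}\label{lem:spectrum}
For large $N$ there are a number $\nu=\frac47(\sqrt7-1)+o(1)\in(0.94,0.9405)$ and a nonzero, $G$-invariant, trace-free and divergence-free tensor $h_0$ of order $0$, tangent to $Y$, with the following property. The solutions of $\cL_Ck=0$ of order $\alpha$, with $1-\frac n2\le\operatorname{Re}\alpha\le\frac14$, are the multiples of $r^{-\nu}h_0$ and the linear combinations of $dt^2$ and $g_C$.
\end{lemma}

\subsection{The smoothing}
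For a metric \eqref{eq:ansatz}, let $\mathcal V$ be the volume of the orbits, $S_i=x_i'/2x_i$ their principal curvatures, $H=\sum d_iS_i$ and $|S|^2=\sum d_iS_i^2$. The letter $e$ runs over the orthonormal frame of an orbit obtained from the standard basis of $\fm$, and $S_e$ is the principal curvature of $e$. The following proposition is proved in appendix \ref{app:existence}.

\begin{proposition}\label{pro:existence}
For large $N$, $M$ has a smooth complete Ricci-flat metric \eqref{eq:ansatz} such that
\begin{gather}
0<S_i\le CS_1,\qquad |S_i'|\le CS_1S_i,\label{eq:convex}\\
|\Rm|=o(H^2),\qquad |\nabla_\ell\Rm|+\sum_eS_e^{-1}\|R(\partial_\ell,e)\|_{\mathrm{op}}^2=o(H|S|^2).\label{eq:curv}
\end{gather}
Here $C$ is independent of $N$, and $o(\cdot)$ refers to $N\to\infty$, uniformly on $M$. In the coordinate $r=c\,(\int_0^\ell\mathcal V)^{1/n}$, with a suitable constant $c$, there are tensors $k_j$ of order $0$ such that
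\begin{equation}\label{eq:expansion}
g=g_C+\sum_{j\ge1,\ j\nu<n-3}r^{-j\nu}k_j+O(r^{3-n})\qquad(r\to\infty),
\end{equation}
and this expansion can be differentiated.
\end{proposition}

The large dimension gives a direct proof of an inequality of Morawetz type \cite{Mo}. For $L>0$ put $f_L=\ell/\sqrt{\ell^2+L^2}$ and $A_L=f_L\nabla_\ell+\frac12(f_L'+Hf_L)$. The operator $A_L$ is skew-adjoint.

\begin{lemma}\label{lem:morawetz}
For large $N$ and compactly supported $u$ we have, uniformly in $L$,
\begin{gather}
\|\ell^{-1}u\|_{L^2}^2\lesssim\|\nabla u\|_{L^2}^2\le2\langle\cL u,u\rangle,\label{eq:coercive}\\
\int f_L'|\nabla_\ell u|^2+f_L\sum_eS_e|\nabla_eu|^2+f_L\ell^{-3}|u|^2\lesssim\langle\cL u,A_Lu\rangle.\label{eq:morawetz}
\end{gather}
\end{lemma}

\begin{proof}
We have $H'=-|S|^2$ and $H\ge pS_1$. By \eqref{eq:convex}, $S_1\ge1/(C\ell)$ and $|S|^2=o(H^2)$. In a radially parallel frame put $\tilde u=\mathcal V^{1/2}u$. The radial part of $\cL$ becomes $-\partial_\ell^2+U$, where $U=\frac14H^2-\frac12|S|^2$. By \eqref{eq:convex},
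\[
U\ge\tfrac15H^2,\qquad -U'\ge\tfrac13H|S|^2\ge cN^2\ell^{-3}.
\]
The first inequality and \eqref{eq:curv} give \eqref{eq:coercive}. Integration by parts gives
\[
\langle\cL u,A_Lu\rangle=\int f_L'\big|\nabla_\ell u+\tfrac H2u\big|^2+f_L\sum_eS_e|\nabla_eu|^2-\big(\tfrac12f_LU'+\tfrac14f_L'''\big)|u|^2+f_L\mathcal R,
\]
where $|\mathcal R|\le2\sum_e\|R(\partial_\ell,e)\|_{\mathrm{op}}|u||\nabla_eu|+|\nabla_\ell\Rm||u|^2$. Since $f_L'''\le Cf_L\ell^{-3}$, the terms containing $f_L'''$ and $\mathcal R$ are absorbed by \eqref{eq:curv}. Finally $f_L'H^2\le n^2f_L\ell^{-3}$, which gives \eqref{eq:morawetz}.
\end{proof}

From now on $N$ is fixed and large, and implicit constants may depend on it.

\subsection{Rescaled metrics and elliptic estimates}
Let $\varphi'=n\mathcal V^{-1}\int_0^\ell\mathcal V$. Then $\Delta\varphi=n$ and $\nabla\varphi=r\partial_r$. Since $H$ decreases, $\varphi''=n-H\varphi'\ge0$. Together with $S_i>0$ this gives $\nabla^2\varphi\ge0$. Let $g_a$ be $a^2$ times the pull-back of $g$ by the diffeomorphism $r\mapsto r/a$ of $M$. Then
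\begin{equation}\label{eq:scaling}
a\partial_ag_a=2(g_a-\nabla^2\varphi_a),\qquad\nabla^2\varphi_a\ge0,
\end{equation}
where $\varphi_a$ is the rescaled function. This tensor is trace-free, divergence-free and annihilated by $\cL_a$. It does not vanish on the zero section. Let $J_a=\partial g_a/\partial(a^\nu)$.

When we work with $g_a$, $\ell$ is the $g_a$-distance to the zero section, $\rho=\sqrt{\ell^2+a^2}$, and the \emph{core} is $\{\ell\le a\}$. By \eqref{eq:expansion} and scaling,
\begin{equation}\label{eq:ga}
\big|\nabla^i(\partial/\partial(a^\nu))^jg_a\big|\lesssim_i\rho^{-i-j\nu},\qquad1\le j\le n-3 .
\end{equation}
For $R\ge4a$ let $M_R=\{R/2\le\rho\le2R\}$, and for $a\le R<4a$ let $M_R=\{\rho\le2R\}$. We use the scale invariant norms
\[
\|v\|_{i,R}=\sum_{j\le i}R^{j-n/2}\|\nabla^jv\|_{L^2(M_R)} .
\]
Let $\Pi v\in\R^3$ consist of the $L^2$ pairings of $v$ with $dt^2$, $g_a$ and $J_a$ over the core.

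\begin{lemma}\label{lem:elliptic}
For $i\ge2$ the estimate
\[
\sup_RW(R)^{-1}\|v\|_{i,R}\lesssim\sup_RW(R)^{-1}R^2\|\cL_av\|_{i-2,R}
\]
holds uniformly in $a$, whenever its left side is finite, in the following two cases.
\begin{enumerate}
\item[(a)] $W=R^\alpha$ with $\nu+2-n<\alpha<-\nu$. In this case $\cL_a$ is an isomorphism.
\item[(b)] $W=R^\alpha+\mu R^{\alpha'}$ with $\alpha,\alpha'\in(0,\frac14)$, uniformly in $\mu\ge0$, provided $\Pi v=0$.
\end{enumerate}
Moreover $k_1$ in \eqref{eq:expansion} is a nonzero multiple of $h_0$.
\end{lemma}

\begin{proof}
By scaling let $a=1$. By \cite{LMc}, $\cL$ is Fredholm in the weight $R^\alpha$ unless $\alpha$ is the real part of the order of a solution on the cone, and at such an $\alpha$ the index jumps by the number of these solutions. (The dyadic supremum norms follow by interpolation between nearby weights.) The orders are symmetric about $1-n/2$, where $\cL$ is an isomorphism by \eqref{eq:coercive}. Lemma \ref{lem:spectrum} now gives (a). It also shows that for $0<\alpha<\frac14$ the operator is onto with a three dimensional kernel, which is therefore spanned by $dt^2,g,J_1$. Splitting $\cL v$ into two parts gives (b). Finally $J_1=r^{-\nu}k_1+O(r^{-2\nu})$. So $\cL_C(r^{-\nu}k_1)=0$, and $k_1\ne0$ by (a).
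\end{proof}

We normalise $h_0$ so that $k_1=h_0$.

\section{Collapse of the core}\label{sec:collapse}
\noindent
In this section we prove that a small incoming wave makes the core collapse, and that this is stable under all small perturbations of the data.

\subsection{The data and the reduced equation}
Fix a smooth function $\phi$ which is even about $t=-2$, equal to $1$ on $[-2,-1]$, nonincreasing for $t\ge-2$, and equal to $-t$ for $t\ge-\frac12$. With a normalising constant $c$, the function
\[
\psi(t,r)=c\int_{-1}^1\phi(t+r\xi)(1-\xi^2)^{(n-3-2\nu)/2}d\xi
\]
solves $\psi_{tt}=\psi_{rr}+(n-1-2\nu)\psi_r/r$ with $\psi(t,0)=\phi(t)$. Hence
\begin{equation}\label{eq:linearwave}
(\partial_t^2+\cL_C)(\psi r^{-\nu}h_0)=0 .
\end{equation}
At $t=-2$ we have $\psi_t=0$ everywhere and $\psi=1$ for $r\le1$.

Let $a_0=\eps^{1/\nu}$. On $\{r\le5\}$ the metric $g_{a_0}+\eps(\psi(-2,r)-1)r^{-\nu}h_0$ has scalar curvature $O(\eps^2)$, supported in $r\ge1$. Solving an ordinary differential equation, we find a radial conformal factor $1+O(\eps^2)$, equal to $1$ for $r\le1$, which makes it scalar-flat. Call the resulting $G$-invariant metric $g^{(\eps)}$.

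\begin{definition}
Smooth vacuum data on $\{r\le20\}\subset M$ are \emph{admissible}, with parameters $n_0,C_0,\eps,\varkappa$, if their $C^{n_0}$ distance from $(g_C,0)$ on $\{r\ge1\}$ is less than $C_0\eps$, and their $C^{n_0}$ distance from $(g^{(\eps)},0)$ on $\{r\le3\}$ is less than $\varkappa$.
\end{definition}

The time and the speed of the collapse depend on the data. We therefore describe the same solution in a family of gauges, indexed by $\lambda\in\R^4$ with $|\lambda|<\frac1{100}$. Let $\zeta$ be a cutoff equal to $0$ for $t\le-1$ and to $1$ for $t\ge-\frac12$, and put
\[
\hphi=\phi+\zeta\cdot(\lambda_2+\lambda_3t),\qquad a(t)=(\eps\hphi(t))^{1/\nu},\qquad\g=-dt^2+g_{a(t)}+h .
\]
For $0<s\le\frac18$ let $t_*$ be the time at which $\hphi=s$. We work on $[-2,t_*]$, where $\hphi\asymp s+t_*-t$.

Let $\partial=(\partial_t,\nabla)$ be the torsion-free connection on spacetime whose only Christoffel symbols $\hat\Gamma$ are those of $g_{a(t)}$. Its curvature $\hat R$ is made of $\Rm(g_a)$ and $\nabla\partial_tg_a$. In the wave gauge $\g^{\mu\nu}(\Gamma-\hat\Gamma)^\kappa_{\mu\nu}=0$ the vacuum equations take the form
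\[
\g^{\mu\nu}\partial_\mu\partial_\nu\g=\g^{-1}*\g*\hat R+\g^{-1}*\g^{-1}*\partial\g*\partial\g .
\]
We write this as
\begin{equation}\label{eq:reduced}
\partial_t^2h+\cL_ah=\mathcal N(h)+\mathcal T .
\end{equation}
Here $\mathcal N(h)$ collects the terms without time derivatives. It is a sum of $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients smooth in $h$. Each term of $\mathcal T$ has either two time derivatives, falling on $h$ or $g_a$, or one time derivative and a further factor $h$ or $\nabla h$. There is no term $\nabla\partial_tg_a$ alone, because $\partial_tg_a$ is trace-free and divergence-free.

At $t=-2$ we take the given data with the metric rescaled by $1+\eps\lambda_1$. We take $\g_{00}=-1-\eps\lambda_0$ and $\g_{0i}=0$, and determine $\partial_t\g_{0\mu}$ by the gauge condition. We cut off the data for $h$, and the inhomogeneous term $\mathcal T|_{h=0}$, in $10\le r\le11$. Then $h$ is supported in $r\le20$, and $\g$ is vacuum in the domain of dependence of $\{r\le10\}$.

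\subsection{Estimates up to the collapse}
We fix the numbers
\[
m=\lfloor n/2\rfloor+10,\quad B=m-n/2,\quad\delta=10^{-6}/n,\quad\sigma=\nu+2\delta<0.941,\quad\theta=1-\sigma,\quad\eta=\eps^\delta .
\]
Let $u=\partial_t^{m-1}h$. For $0\le\gamma<\frac12$ put $e_j=\min(\delta+j\theta,B+\gamma)$ and
\[
E_\gamma^2=\int\rho^{-2\gamma}\big(|\partial u|^2+\rho^{-2}|u|^2\big),\qquad
D_\gamma=\max_{1\le j\le m}\sup_RR^{-e_j}\|(R\partial_t)^jh\|_{m-j,R} .
\]
A bound for $D_0$ says that each of the first few time derivatives costs $\rho^{-\sigma}$ instead of $\rho^{-1}$. It is here that $\nu<1$ enters.

\begin{theorem}\label{thm:collapse}
There is $n_0=n_0(n)$ with the following property. Given $C_0$, for every sufficiently small $\eps$ there is $\varkappa>0$ such that, for all admissible data and all $s\in(0,\frac18]$, some $\lambda$ with $|\lambda|\le\eps^{5\delta}$ gives a smooth solution of \eqref{eq:reduced} on $[-2,t_*]$ with
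\begin{equation}\label{eq:result}
E_0+D_0\lesssim\eps,\qquad\|h\|_{m,R}\lesssim\eps^{4\delta}\hphi^{0.065}+\eps R^{0.05} .
\end{equation}
The implicit constants are independent of $\eps$ and $s$.
\end{theorem}

The kernel of $\cL_a$ needs separate treatment. By lemma \ref{lem:elliptic}(a) and the contraction principle, for small $\beta$ the static equation $\cL h=\mathcal N(h)$ has a spatial solution $h^\beta=\beta J_1+O(\beta^2\rho^{-2\nu})$. Let $g_a^\beta$ be the rescaling of $g+h^\beta$. The metrics $-(1+c_0)dt^2+(1+c_1)g_a^\beta$ also solve the static equation. As long as $h$ is small, the inverse function theorem gives a unique decomposition
\[
\g=-(1+c_0(t))dt^2+(1+c_1(t))g_a^{\beta(t)}+w,\qquad\Pi w=0 .
\]
Put $b=((1+c_1)(1+\beta)-1)\hphi$ and $\mu=|c_0|+|c_1|+|b|/\hphi$. For $r\ge a$ we then have
\begin{equation}\label{eq:modes}
h=-c_0dt^2+c_1g_C+\eps b\,r^{-\nu}h_0+O\big(\mu(a/r)^{2\nu}\big)+w .
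\end{equation}

\begin{assumption}[Bootstrap assumption]\label{ass}
The solution is smooth on an interval $[-2,t']\subset[-2,t_*]$, and satisfies there
\[
\|h\|_{m,R}\le\eta R^\delta,\qquad D_0\le\eta,\qquad\mu\le\eps^{4\delta}\hphi^{0.065} .
\]
\end{assumption}

Lemmas \ref{lem:hierarchy} to \ref{lem:linear} are proved under this assumption. They improve its first two inequalities for every $\lambda$. The third is improved by the choice of $\lambda$.

\begin{lemma}\label{lem:hierarchy}
We have $D_\gamma\lesssim E_\gamma+\eps$. Moreover, with $k=\g^{-1}-(-dt^2+g_a)^{-1}$,
\begin{equation}\label{eq:u}
\partial_t^2u+\cL_au-k^{\mu\nu}\partial_\mu\partial_\nu u=F,\qquad\|F\|_{L^2(M_R)}\lesssim R^{\gamma+\delta-1}(\eta E_\gamma+\eps).
\end{equation}
\end{lemma}

\begin{proof}
Apply $R^{j+2}\partial_t^j$ to \eqref{eq:reduced} on $M_R$, where $1\le j\le m-1$. Leave aside $\partial_t^{j+2}h$ and $\cL_a\partial_t^jh$, and for $j=m-1$ also $k^{\mu\nu}\partial_\mu\partial_\nu u$. The remaining terms are products of factors $(R\nabla)^i(R\partial_t)^lh$ and $(R\nabla)^i(R\partial_t)^lg_a$. Each product has at least $j$ time derivatives. It has at most $j+2$ derivatives on the factors $h$, and at most $m$ on any one of them. As $m-1>n/2$, Sobolev multiplication bounds its norm $\|\cdot\|_{\max(m-j-2,0),R}$ by the product of the norms $\|(R\partial_t)^lh\|_{m-l,R}$ and the sizes of the other factors. By \eqref{eq:ga}, a factor $g_a$ with $l\ge1$ has size $O(\eps R^{\delta+l\theta})$.

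If no factor $h$ is differentiated in time, the product is therefore $O(\eps R^{\delta+j\theta})$. Otherwise it has at least two small factors. We bound the factor $h$ with the largest $l$ by $D_\gamma$, and the others by assumption \ref{ass}. The resulting exponent of $R$ is at least $\min(2\delta+j\theta,B+\gamma+\delta,2B)=e_j+\delta$. So the product is $O(\eta D_\gamma R^{e_j+\delta})$.

The terms $j=m,m-1$ of $D_\gamma$ are bounded by $E_\gamma$. For $1\le j\le m-2$ the order $e_j-j$ lies in $[-n/2,-\nu-\delta]$. Lemma \ref{lem:elliptic}(a), applied to $\partial_t^jh$, bounds the $j$-th term by the $(j+2)$-th term plus $\eps+\eta D_\gamma$. Downward induction gives the first claim. The second follows because $(m-1)\theta\ge B+1$.
\end{proof}

\begin{lemma}\label{lem:static}
We have $\|w\|_{m,R}\lesssim(\eps+D_0)(R^{0.11}+\mu R^{0.05})$ and $\|h\|_{m,R}\lesssim\mu+\|w\|_{m,R}$.
\end{lemma}

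\begin{proof}
The second inequality is the definition of $w$. Subtracting the static equation gives
\[
\cL_aw=\mathcal N(h)-\mathcal N(h-w)+\mathcal T-\partial_t^2h .
\]
By the structure of $\mathcal T$,
\[
R^2\|\cL_aw\|_{m-2,R}\lesssim\eta\|w\|_{m,R}+(\eps+D_0)(R^{2\theta}+\mu R^\theta),
\]
where the last term is absent for $R\ge50$. Since $\theta>0.059$, lemma \ref{lem:elliptic}(b) applies.
\end{proof}

Null geodesics are trapped on the zero section, so \eqref{eq:morawetz} does not control the derivatives $\nabla^{\mathrm{hor}}$ along $\fm_2\oplus\fm_3\oplus\fm_4$ in the core. We recover them from a crude estimate of high order. The point is that its rate of growth does not depend on the order. Let $\|v\|_{(i)}=\sum_{l\le i}a^l\|\nabla^lv\|_{L^2}$.

\begin{lemma}\label{lem:top}
There is $C_1=C_1(n)$ such that, for every $j$, if $n_0\ge2j+2$ and $\eps$ is small depending on $j$, then
\[
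\|h\|_{(2j+1)}+a\|\partial_th\|_{(2j)}\le C(\eps,j)\,a^{-C_1}.
\]
\end{lemma}

\begin{proof}
We first show that $\omega(t)=\sup_M(|\partial h|+\rho^{-1}|h|)$ satisfies $\int\omega\,dt\le C(\eps)$. In this paragraph constants may depend on $\eps$. By lemma \ref{lem:static}, $|\nabla h|+\rho^{-1}|h|\lesssim\hphi^{0.065-1/\nu}\lesssim\hphi^{-0.999}$. Where $\rho\ge\hphi^{1.05}$, we have $|\partial_th|\lesssim\rho^{-\sigma}\lesssim\hphi^{-0.99}$. Where $\rho\le\hphi^{1.05}$ and $\hphi$ is small, we have $|h|\lesssim\hphi^{0.065}$ and $|\partial_t^2h|\lesssim a^{-2\sigma}\lesssim\hphi^{-2.003}$ during the preceding time interval of length $\hphi$. Interpolation in time gives $|\partial_th|\lesssim\hphi^{-0.97}$. All these bounds are integrable.

Let $P=1+a^2\cL_a$ and $U=P^jh$. Normalise the coefficient of $\partial_t^2h$ in \eqref{eq:reduced} to one, and apply $P^j$, which commutes with $\cL_a$. Let $\mathcal E$ be the energy of the resulting wave equation for $U$. By \eqref{eq:coercive}, $\mathcal E\asymp\|\partial U\|_{L^2}^2$. Put $Z=\mathcal E^{1/2}+a^{-1}$. The metric $a^{-2}g_a$ is a fixed metric of bounded geometry, and $h,\partial_th$ are bounded in $L^2$. So elliptic regularity gives
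\[
a^{-1}\|h\|_{(2j+1)}+\|\partial_th\|_{(2j)}\le C_jZ,
\]
and the same norms of one order less are at most $\iota Z+C_{j,\iota}a^{-1}$ for every $\iota>0$.

There are four kinds of terms in $d\mathcal E/dt$.
\begin{enumerate}
\item[i.] The nonlinear terms and their commutators with $P^j$ contribute at most $C_j(\omega+\eta/\hphi)Z^2$, by the Moser inequalities. When $h$ is not differentiated in such a commutator, it is multiplied by a curvature term, which is $O(\rho^{-2})$, or by a time derivative of a coefficient of $P$.
\item[ii.] The time derivative of $g_a$ in $\mathcal E$, and the leading part of $P^j(\partial_tg_a*\partial h)$, contribute at most $CZ^2/\hphi$ with $C$ independent of $j$.
\item[iii.] The leading part of $[\partial_t^2,P^j]$ contributes $4\frac{\dot a}a\langle(a\partial_aP^j)\partial_th,P^j\partial_th\rangle$. By \eqref{eq:scaling}, $a\partial_aP^j$ has a nonnegative scalar principal symbol. G\aa rding's inequality gives
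\[
\langle(a\partial_aP^j)v,P^jv\rangle\ge-\|P^jv\|_{L^2}^2-C_j\|v\|_{L^2}^2 .
\]
For $t\ge-\frac12$ we have $\dot a<0$. So this term is bounded as in ii, up to a term of kind iv.
\item[iv.] The other terms are inhomogeneous or of lower order, and contain a time derivative of $a$. Since $a\le\hphi$, interpolation bounds them by $(Z+C_ja^{-1})Z/\hphi$.
\end{enumerate}
Take $\eps$ so small that $C_j\eta\le1$. Gronwall's inequality gives $Z\le C(\eps,j)\hphi^{-C}$, with $C$ independent of $j$. The interval $t\le-\frac12$ only affects $C(\eps,j)$.
\end{proof}

\begin{lemma}\label{lem:trapping}
If $n_0$ is large, $\eps$ is small, and $\varkappa$ is small depending on $\eps$, then
\[
\|\nabla^{\mathrm{hor}}u\|_{L^2(\ell\le a)}\lesssim a^{-1-\delta/8}\|u\|_{L^2(\ell\le a)}+\eps a .
\]
\end{lemma}

\begin{proof}
The equation expresses $u$ through at most $m-1$ spatial derivatives of $h$ and $\partial_th$. So lemma \ref{lem:top} gives $\|u\|_{(i)}\le C(\eps,i)a^{-C_2}$, with $C_2$ independent of $i$. Interpolation on the core gives
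\[
a\|\nabla u\|_{L^2(\ell\le a)}\lesssim a^{-\delta/8}\|u\|_{L^2(\ell\le a)}+C(\eps,i)a^{(i-1)\delta/8-C_2}.
\]
Fix $i$ with $(i-1)\delta/8\ge C_2+3$. This determines $n_0$, and proves the lemma when $a\le a_1$ for some $a_1=a_1(\eps)>0$.

For $a\ge a_1$ we use that the data are nearly invariant. Lift to $\widetilde M$, and let $\Xi$ run over a basis of the Killing fields of $G$. In the core,
\[
a|\nabla^{\mathrm{hor}}u|\lesssim|u|+\sum_\Xi|\pounds_\Xi u| .
\]
The Lie derivative $\pounds_\Xi h$ solves the linearisation of \eqref{eq:reduced}. While $a\ge a_1$, its coefficients are bounded in terms of $\eps$ by lemma \ref{lem:top}. Its data on $\{r\le3\}$ are at most $C(\eps)\varkappa$, and the core lies in the domain of dependence of this set. Hence $\|\pounds_\Xi u\|_{L^2(\ell\le a)}\le\eps a_1^2$ for small $\varkappa$.
\end{proof}

\begin{lemma}\label{lem:energy}
We have $E_0+D_0\lesssim\eps$.
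\end{lemma}

\begin{proof}
For the data $(g^{(\eps)},0)$, the solution near $t=-2$ in $r<1$ is $h=-\eps\lambda_0dt^2+\eps\lambda_1g_{a_0}$, which is static. So $E_0(-2)\lesssim\eps$ if $\varkappa$ is small. Let $\gamma=\frac12-\frac\delta4$ and
\[
\mathcal Y=\eps^2+\int(\eta E_\gamma+\eps)E_\gamma\,dt .
\]
We pair \eqref{eq:u} with $\partial_tu$, and with $A_Lu$ for $L=R+a(t)$, $0\le R\le50$, and integrate by parts. The vector field $f_L\nabla\ell$ is smooth and bounded. Its spatial derivative is $O(\rho^{-1})$, and its time derivative is $O(\eps\rho^{-\nu})$ by \eqref{eq:expansion}. The zeroth order coefficient of $A_L$ obeys these bounds with one more factor $\rho^{-1}$. Also $|k|+\rho|\partial k|\lesssim\eta\rho^\delta$. Hence all errors caused by $k$ and by the time dependence are bounded by $\eta\rho^{\delta-1}(|\partial u|^2+\rho^{-2}|u|^2)$. Since $2\gamma+\delta>1$, these errors and the terms containing $F$ integrate to $O(\mathcal Y)$.

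The first multiplier and \eqref{eq:coercive} give $\sup E_0^2\lesssim\mathcal Y$. The second then shows that the time integral of the left side of \eqref{eq:morawetz} is $O(\mathcal Y)$, uniformly in $R$. For $R=0$ this controls $\rho^{-3}|u|^2$, and $\rho^{-1}|\nabla_eu|^2$ except for horizontal $e$ in the core. Summing over dyadic $R$ with the weights $R^{1-2\gamma}$ controls $\rho^{-2\gamma}|\nabla_\ell u|^2$. Finally, pairing \eqref{eq:u} with $\rho^{-2\gamma}u$ controls $\rho^{-2\gamma}|\partial_tu|^2$ by the spatial derivatives. Altogether
\[
\sup E_0^2+\int\Big(E_\gamma^2+a^{-3}\|u\|^2_{L^2(\ell\le a)}\Big)dt\lesssim\mathcal Y+\int a^{-2\gamma}\|\nabla^{\mathrm{hor}}u\|^2_{L^2(\ell\le a)}dt .
\]
By lemma \ref{lem:trapping}, the last integrand is $O(a^{\delta/4-3}\|u\|^2_{L^2(\ell\le a)}+\eps^2)$. As $a$ and $\eta$ are small, everything on the right except $O(\eps^2)$ is absorbed. Lemma \ref{lem:hierarchy} then bounds $D_0$.
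\end{proof}

Lemmas \ref{lem:static} and \ref{lem:energy} give \eqref{eq:result}. Since $\eps^{4\delta}\hphi^{0.065}\lesssim\eps^{2\delta}a^\delta$, this improves the first two inequalities of assumption \ref{ass}. We turn to the third.

\begin{lemma}\label{lem:linear}
We have $|c_0/\eps-\lambda_0|+|c_1/\eps-\lambda_1|+|b+\hphi-\phi|\lesssim\eps^{1/(20n)}$.
\end{lemma}

\begin{proof}
Let $r_1=\eps^{1/10}$. Integrating the bound for $D_0$ in time, we see that $v=\g+dt^2-g_C$ satisfies $|\partial^iv|\lesssim\eps r^{-1-i}$ for $r\ge r_1$ and $i\le2$. Therefore $(\partial_t^2+\cL_C)v=O(\eps^2r^{-4})$ in $r_1\le r\le1-t$. The difference of the connections of $g_a$ and $g_C$ gives no linear term here, because $r^{-\nu}h_0$ is trace-free and divergence-free. By \eqref{eq:linearwave},
\[
v_0=\eps(-\lambda_0dt^2+\lambda_1g_C+\psi r^{-\nu}h_0)
\]
solves the linear equation, and its data differ from those of $v$ by $O(\eps^2)$ in energy norm. Cutting off $v-v_0$ in $r_1\le r\le2r_1$ produces an error of $L^2$ norm $O(\eps r_1^{n/2-3})=O(\eps^2)$. Inequality \eqref{eq:coercive} passes to the cone. So the energy estimate in $\{r\le1-t\}$ bounds the $H^1$ norm of $v-v_0$ in $r\ge2r_1$ by $C\eps^2$. In particular its root mean square on the section $r=\eps^{1/n}$ is $O(\eps^2r^{1-n/2})=O(\eps^{3/2})$. On this section $w=O(\eps r^{0.05})$ and $\psi=\phi+O(r^2)$. Compare with \eqref{eq:modes}, in which $dt^2$, $g_C$ and $h_0$ are orthogonal.
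\end{proof}

\begin{proof}[Proof of theorem \ref{thm:collapse}]
Let $\mathcal U$ be the open set of $(\lambda,s)$ for which assumption \ref{ass} holds on $[-2,t_*]$ with strict inequalities. On its closure in $\{s>0\}$ the solution exists and satisfies the assumption, by the usual continuation criterion. There we define the continuous map
\[
\Phi_s(\lambda)=\big(c_0(t_*)/\eps,\ c_1(t_*)/\eps,\ b(t_*),\ b(t_*-s)\big).
\]
We claim that every zero of $\Phi$ lies in $\mathcal U$ and has $|\lambda|\lesssim\eps^{6\delta}$.

Let $s\le\Delta\le1$ and $I_\Delta=[t_*-\Delta,t_*]$, and evaluate \eqref{eq:modes} at $r=\Delta^{1.02}$. On $I_\Delta$ its last two terms are $O(\eps\Delta^{0.112})$. As $|\partial_t^3h|\lesssim\eps r^{-3\sigma}$, its left side is within $O(\eps\Delta^{0.12})$ of a quadratic polynomial in $t$. Hence, on $I_\Delta$, $c_0/\eps$ and $c_1/\eps$ are within $O(\Delta^{0.07})$ of quadratic polynomials, and $b_1=b+\hphi-\phi$ is within $O(\Delta^{1.07})$ of one. By lemma \ref{lem:linear} the last distance is at most
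\[
C\min(\Delta^{1.07},\eps^{1/(20n)})\lesssim\eps^{6\delta}\Delta^{1.065}.
\]
Compare the polynomials on $I_\Delta$ and $I_{\Delta/2}$, and sum the geometric series for their Taylor coefficients at $t_*$. We obtain a single affine function $A$, with coefficients $O(\eps^{6\delta})$, such that on every $I_\Delta$
\[
|b_1-A|\lesssim\eps^{6\delta}\Delta^{1.065},\qquad|c_i-c_i(t_*)|\lesssim\eps\Delta^{0.07}.
\]
At a zero of $\Phi$, the affine function $\lambda_2+\lambda_3t$ equals $b_1$ at $t_*$ and at $t_*-s$. So it differs from $A$ by $O(\eps^{6\delta}s^{0.065}\Delta)$ on $I_\Delta$. Together with lemma \ref{lem:linear} this gives $|\lambda|\lesssim\eps^{6\delta}$ and $\mu\lesssim\eps^{6\delta}\hphi^{0.065}$. All three inequalities of the assumption are now strict, which proves the claim.

By the claim and the homotopy invariance of the Brouwer degree, the degree of $\Phi_s$ on $\{\lambda:(\lambda,s)\in\mathcal U\}$ is independent of $s$. We compute it at $s=\frac18$. If $|\lambda|\le\eps^{5\delta}$, lemma \ref{lem:linear} gives $\mu\lesssim\eps^{5\delta}$ as long as the assumption holds. So by continuity in $t'$ this ball belongs to $\mathcal U$. It contains all zeros, and on it
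\[
\Phi_{1/8}(\lambda)=\big(\lambda_0,\ \lambda_1,\ -\lambda_2+\lambda_3/8,\ -\lambda_2+\lambda_3/4\big)+O(\eps^{10\delta}).
\]
The degree is therefore $\pm1$, and $\Phi_s$ has a zero for every $s$.
\end{proof}

\subsection{Continuation outside the future of the core}
We continue the solution past $t_*$, changing the equation only in a region which the core can influence. For $t\ge t_*$ the symbols $a$, $\rho$ and $\cL_a$ keep their values at $t_*$.

\begin{proposition}\label{pro:continuation}
Let $s$ be small depending on $\eps$. Then the metric of theorem \ref{thm:collapse} extends to $\{t_*\le t\le1,\ t\le t_*+4\rho\}$ as a solution of reduced Einstein equations, with the same cutoff at $r\ge10$. There it differs from $-dt^2+g_a$ by $O(\eps)$ in $C^0$, and by $O(\eps)$ in $H^m$ on $\{r\ge\frac13\}$, uniformly in $s$.
\end{proposition}

\begin{proof}
For $t\ge t_*$ replace $g_{a(t)}$, in the definitions of $h$ and of the gauge, by its Taylor polynomial $\hat g$ of degree $m$ at $t_*$. This does not change $\partial_t^jh(t_*)$ for $j\le m$. Write the reduced equation as $\partial_t^2h+\cL_ah=\mathcal F$. We now take
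\[
\sigma=0.98,\qquad\theta=0.02,\qquad\delta=0.03,\qquad\eta=\eps^{1/2},
\]
and solve instead
\[
\partial_t^2h+\cL_ah=\chi\big((t-t_*)\rho^{-\sigma}\big)\mathcal F,
\]
where $\chi=1$ on $[0,5]$ and $\chi=0$ on $[6,\infty)$. Assume that $D_0\le\eta$, and that $\|h\|_{m,R}\le\eta R^\delta$ whenever $M_R$ meets the support of the cutoff. By \eqref{eq:result} these hold at $t_*$ with $C\eps$ in place of $\eta$, if $s$ is small.

On the support of the cutoff, \eqref{eq:ga} gives $|(\rho\nabla)^i(\rho\partial_t)^l(\hat g-g_a)|\lesssim\eps\rho^{\delta+l\theta}$ for $l\ge0$, since $\sigma-\delta>\nu$. Each derivative $\rho\partial_t$ of the cutoff gains $\rho^\theta$. So the proof of lemma \ref{lem:hierarchy} applies, with $k$ multiplied by the cutoff. Products in which no $h$ is differentiated in time still have a factor $\eps$, because $\eta^2=\eps$. Both $F$ and $k$ are supported where
\[
\rho^{\delta-1}\lesssim(t-t_*)^{-97/98},
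\]
which is integrable in time. The plain energy estimate for \eqref{eq:u}, with $\gamma=0$, therefore gives $E_0+D_0\lesssim\eps$.

If $t-t_*\lesssim R^\sigma$, integration in time gives
\[
\|h\|_{m-1,R}\lesssim\eps R^\delta+\eps(t-t_*)R^{\delta-\sigma}\lesssim\eps R^\delta .
\]
The interior elliptic estimate and the equation raise $m-1$ to $m$. This closes the bootstrap up to $t=1$. The cutoff equals one in the region of the statement.
\end{proof}

\section{Extension of the light cone to null infinity}\label{sec:exterior}
\noindent
In this section we place the vertex of the static cone $-dt^2+g_C$ in an asymptotically flat vacuum spacetime in which it is visible from infinity. Nothing here depends on $\eps$. We use the following published results, which hold in all dimensions $n\ge3$.
\begin{enumerate}
\item[(A)] \emph{Localised deformation} \cite{Co,CS,CD,CH}. Consider smooth initial data on a compact connected domain with smooth boundary. Suppose they have no KIDs, that is, the adjoint of the linearised constraint map is injective. Then every sufficiently small smooth change in the value of the constraint map, supported in a fixed compact subset of the interior, is realised by a smooth change of the data which vanishes outside the domain. The $C^k$ norm of the latter is bounded linearly by the $C^{k+2}$ norm of the former, uniformly for data close in $C^{k+5}$. The same holds for the scalar curvature map if there is no static potential, for instance if the scalar curvature is not constant.
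\item[(B)] \emph{Mean convex handles} \cite[theorem 3.1]{LM}. Suppose a disc of dimension at most $n-2$ is attached orthogonally, from outside, to a domain whose boundary has positive mean curvature. Then the corresponding handle can be attached in an arbitrarily small neighbourhood of the disc, keeping the mean curvature positive.
\item[(C)] \emph{Characteristic problem} \cite[theorem 1.1]{CTG}. The maximal development of smooth vacuum data on two transversally intersecting null hypersurfaces contains a future neighbourhood of them.
\end{enumerate}

\subsection{Surgery on a section}
\begin{lemma}\label{lem:handles}
The truncated cone $\{r\le1\}$ is contained in a compact domain $\Omega$ of a scalar-flat manifold, smooth away from the vertex, such that $\partial\Omega$ is diffeomorphic to $\mathbb S^{n-1}$ and has positive mean curvature. The boundary agrees with $\{r=1\}$ near some point $y_0\in Y$, and the interior of $\Omega\setminus\{r\le1\}$ contains a ball on which the time symmetric data have no KIDs.
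\end{lemma}

\begin{proof}
The manifold $Y$ bounds the orientable disc bundle of $M$. Make a copy of this bundle simply connected by surgery on circles, and remove a ball. We obtain a simply connected cobordism from $\mathbb S^{n-1}$ to $Y$. By \cite[theorem 8.1]{Mi} it has a decomposition without handles of index $0$, $1$ or $n$. Seen from $Y$, it consists of handles of index between $1$ and $n-2$. We attach them one at a time, avoiding a neighbourhood of a point $y_0$.

Suppose the metric is scalar-flat near the domain built so far, and let $D$ be the core disc of the next handle. Extend the metric so that $D$ meets the boundary orthogonally. Solving the linear equation for a conformal factor in Taylor series across a hypersurface containing $D$, we make the scalar curvature vanish to infinite order on $D$. This changes nothing near the old domain. Choose a connected compact domain, disjoint from the old one, whose interior contains the points of $D$ in the support of the scalar curvature. We may assume that the scalar curvature is not constant on it. Cut off to a thin neighbourhood of $D$, the scalar curvature is arbitrarily small in every $C^k$. So (A) removes it near $D$, and then (B) attaches the handle.

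In the first step we choose the extension near the centre of $D$ to be a piece of the scalar-flat metric $v^{4/(n-2)}dx^2$, where $v=\sum_i|x-x_i|^{2-n}$ has many poles in general position. The construction can leave a small ball of this piece unchanged. A local Killing field of it is a Euclidean conformal field $X$ with $Xv+\frac{n-2}{2n}(\dv X)v=0$. By analytic continuation $X$ vanishes at every pole. As $X$ is a polynomial of degree at most two, $X=0$. A conformally flat metric with a static potential is, on an open set, a warped product of an interval and a space form \cite{Ko}, and so has local Killing fields. Hence the ball has no KIDs.
\end{proof}

We place $\Omega$ at time $t=1$, and join its time symmetric local development to the region $\{0<r<t\le1\}$ of the static cone.

\subsection{A regular outgoing null hypersurface}
Let $\mathbf m$ be the Minkowski metric. Let $Z$ stand for the spacetime translations and the spatial rotations.

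\begin{lemma}\label{lem:null}
The vacuum spacetime above extends to a future neighbourhood of a complete outgoing null hypersurface $\mathcal H$ issuing from $\partial\Omega$. Near the far part of $\mathcal H$ there are coordinates in which $\mathcal H=\{x^0=|x|\}$ and
\begin{equation}\label{eq:jets}
|Z^I(\g-\mathbf m)|\le C_I|x|^{-40}\quad\text{on }\mathcal H,\text{ for all }I.
\end{equation}
\end{lemma}

\begin{proof}
On the incoming null hypersurface from $\partial\Omega$ we take the induced data. On $\mathcal H$, with affine parameter $v$, we prescribe the metric $f^2\hat\gamma(v)$, where $\hat\gamma$ has a fixed volume form. The Raychaudhuri equation is
\[
f''=-\frac{|\hat\gamma'|^2}{4(n-1)}f,
\]
and $f'>0$ initially. We let $\hat\gamma$ agree with the induced data for very small $v$, and then stop it. Afterwards we move it along a fixed path to a conformally round metric, at speed at most $\iota/(1+v)$. On this path $\int(1+v)|\hat\gamma'|^2dv=O(\iota)$, so $f'$ stays positive for small $\iota$. From then on we keep $\hat\gamma$ constant, and $f$ is affine on each generator. Thus the far part of $\mathcal H$ has the metric $r^2g_{\mathbb S^{n-1}}$ for a new affine parameter $r$. Now apply (C).

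In the rest of the proof, bounds are preserved by $r\partial_r$ and by rotations. Let $\underline L$ be the null normal of the spheres with $\g(\partial_r,\underline L)=-2$. In an orthonormal frame, the torsion $\zeta$ and the second fundamental form $\underline\chi$ of $\underline L$ satisfy
\[
\partial_r\zeta+\frac nr\zeta=0,\qquad
\partial_r\underline\chi+\frac{n-1}{2r}\underline\chi+\frac{\tr\underline\chi}{2r}I=-\frac{n-2}{r^2}I+O(|\nabla\zeta|+|\zeta|^2).
\]
Hence the spacetime connection along $\mathcal H$ differs from that along a Minkowski light cone by $O(r^{(1-n)/2})$. On $\mathcal H$ the wave operator is
\begin{equation}\label{eq:box}
\Box F=-\Big(\partial_r+\frac{n-1}{2r}\Big)\underline LF+\Delta F-\tfrac12\tr\underline\chi\,\partial_rF+\zeta*\nabla F,
\end{equation}
where $\Delta$ and $\nabla$ belong to the spheres. Let $x^\mu$ take their Minkowski values on $\mathcal H$ and solve $\Box x^\mu=0$ to infinite order there. By \eqref{eq:box}, $\underline Lx^\mu$ takes its Minkowski value up to $O(r^{-50})$. So the $x^\mu$ are coordinates for large $r$. Moreover $k^{\mu\nu}=\g^{\mu\nu}-\mathbf m^{\mu\nu}$ is $O(r^{-50})$ on $\mathcal H$, and so is every component of the Hessian $\mathbf D^2x^\mu$ with an index tangent to $\mathcal H$.

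The vacuum equations give $\Box k^{\mu\nu}=2\g(\mathbf D^2x^\mu,\mathbf D^2x^\nu)$. The remaining component of the Hessian is of size $\underline Lk$. It does not occur quadratically on the right, because the conormal of $\mathcal H$ is null. So \eqref{eq:box} is a linear transport equation for $\underline Lk$. Differentiating in $x^0$, we find inductively that each $F=\underline L\partial_0^jk$ satisfies
\[
\partial_rF+\Big(\frac{n-1}{2r}+O(r^{-2})\Big)F=O(r^{-41}).
\]
As $n$ is large, $F=O(r^{-40})$.
\end{proof}

\subsection{The asymptotically flat end}
Fix $\tau\in(\frac{n-2}2,n-2)$ and a large $R$. For $R_1<R$ close to $R$, the spacetime of lemma \ref{lem:null} induces vacuum data $(g,K)$ on the thin shell $\{x^0=R,\ R_1\le|x|\le R\}$.

\begin{lemma}\label{lem:end}
These data extend to smooth vacuum data on $\mathcal S=\{|x|\ge R_1\}$, asymptotically flat of rate $\tau$, with $|Z^I(g-dx^2,K)|\lesssim R^{-37}(R/|x|)^\tau$ for spatial $Z^I$ with $|I|\le m$.
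\end{lemma}

\begin{proof}
Extend the data with the bounds \eqref{eq:jets}, up to order $m+3$, so that they are Euclidean for $|x|\ge R+1$. The error in the constraints vanishes for $|x|\le R$. Rescale so that this sphere has radius one.

Mao and Tao \cite{MT} constructed a right inverse of the linearised constraint operator at the Euclidean data. It is given by convolution with homogeneous kernels of degrees $2-n$ and $1-n$, smooth away from the origin and supported in any prescribed convex cone. Split the source by a partition of unity in the angle, use a narrow outward cone for each piece, and average over rotations. This gives a right inverse which preserves support in $\{|x|\ge1\}$ and commutes with rotations and dilations. By the Schauder estimates it maps the weighted H\"older space $C^{0,1/2}_{\tau+2}$ to $C^{2,1/2}_\tau\times C^{1,1/2}_{\tau+1}$.

It is therefore bounded, uniformly in $R$, in the norms
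\[
\sum_{i+|I|\le m}R^{-i}\|(x\cdot\partial)^iO^Iv\|
\]
built on these spaces, where $O$ denotes rotations. The product estimates in these norms are uniform in $R$, and the extended data have size $O(R^{-37})$. The contraction principle gives a correction of this size supported in $\{|x|\ge1\}$. Taking difference quotients of the fixed point equation along rotations and dilations shows that it is smooth, with the same decay for all such derivatives.
\end{proof}

\begin{lemma}\label{lem:far}
Let $R$ be large. Consider the reduced Einstein equations in wave coordinates for $\g=\mathbf m+h$, with smooth decaying data on $\{x^0=R,\ |x|\ge R-1\}$ such that
\[
E=\sum_{|I|\le m-4}\big\|(2x^0+|x|)^{20-n/2}\partial Z^Ih\big\|_{L^2}\le\tfrac14 .
\]
Then the solution exists in $\{x^0\ge R,\ |x|\ge x^0-\frac12-R/(2x^0)\}$, and $|\partial^ih|\lesssim|x|^{-18}$ there for $i\le3$.
\end{lemma}

\begin{proof}
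Assume $E\le1$ on the slices of this region. The Sobolev inequality on shells of unit thickness and Hardy's inequality give the pointwise bound. The inner boundary is then spacelike, and the weight decreases along future causal curves, so both contribute with a good sign to the energy identity. The nonlinear terms are $h*\partial^2h$ and $\partial h*\partial h$. Sobolev multiplication on the shells shows that the energy norm grows at a rate at most $C(x^0)^{-17}E^2$. This improves the assumption.
\end{proof}

In such a metric the outgoing and incoming null hypersurfaces from the spheres $|x|=R'\ge R_1$ are $C^1$ close to those of Minkowski spacetime, by the geodesic equation. In particular the outgoing ones are complete and form a regular foliation.

\subsection{The initial hypersurface}\label{sub:sigma}
Let $\mathsf u$ be the optical function near $\mathcal H$ which equals the distance from $\partial\Omega$ on $\Omega$. It is regular in a slab $0\le\mathsf u\le\mathsf u_0$ between $\Omega$ and $\{x^0=R\}$. We take $R_1$ so close to $R$ that the thin shell lies in this slab. For a much smaller $t_1>0$, let $\Sigma_0$ be the spacelike hypersurface obtained by joining the following pieces and rounding the corners.
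\begin{enumerate}
\item[i.] The set $\{t=t_1,\ r\le t_1/4\}$ in the static cone.
\item[ii.] A spacelike radial graph in the static cone, which reaches $\Omega$ at $r=1-t_1/2$.
\item[iii.] The part of $\Omega$ from there out to $\mathsf u=t_1/4$.
\item[iv.] A hypersurface in the slab, up to $\mathcal S$, on which $\mathsf u$ decreases slowly and stays positive.
\item[v.] The part of $\mathcal S$ from there to infinity.
\end{enumerate}
It carries vacuum data with one conical point and one asymptotically flat end, and it contains the ball without KIDs. Let $\mathcal K$ consist of the part of the static cone between $\Sigma_0$ and $\Omega$, and the part of the slab between $\Sigma_0\cup\Omega$ and $\{x^0=R\}$. It is compact after removing a neighbourhood of the axis. Past directed causal curves can leave it only through $\Sigma_0$ or the axis.

The null geodesic which leaves the axis at time $1.03\,t_1$ in the direction $y_0$ continues along $\mathsf u=1.03\,t_1$, and arrives at a point of $\mathcal S$ with $|x|>R_1$. We now scale the spacetime by $100/t_1$ and translate $t$, but keep the original units for the coordinates $x^\mu$ and for lengths in the end. Then $\Sigma_0=\{t=-2\}$ for $r\le20$, and
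\begin{equation}\label{eq:visible}
\text{the point $t=1$ of the axis is joined to the interior of $\mathcal S$ by a null geodesic in $\mathcal K$.}
\end{equation}

\section{Incompleteness of the future null infinity}\label{sec:main}
\noindent
In this section we state and prove the main theorem.

\begin{definition}
Let $\Sigma$ be a connected $n$-manifold which is diffeomorphic to the exterior of a Euclidean ball outside a compact set. We denote by $\mathcal A(\Sigma)$ the set of smooth vacuum data $(g,K)$ on $\Sigma$ with
\[
\partial^i(g-dx^2)=O(|x|^{-\tau-i}),\qquad\partial^iK=O(|x|^{-\tau-1-i})\qquad(i\le n_0),
\]
with the topology of the corresponding weighted $C^{n_0}$ norm. In the maximal globally hyperbolic development, $C_{R'}$ and $\underline C_{R'}$ denote the future outgoing and incoming null hypersurfaces from the sphere $|x|=R'$. Their generators are affinely parametrised, with initial energy one relative to $\Sigma$.
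\end{definition}

If future null infinity is complete, then the generators of $\underline C_{R'}$ continue beyond a fixed $C_{R_0}$ for an affine length which tends to infinity with $R'$ \cite{Ch3}. The negation of this is the notion of naked singularity used in \cite{RS}.

\begin{theorem}\label{thm:main}
Let $N$ be a sufficiently large power of two, $p=N/4+1$, $q=3N/4-2$,
\[
n=1+p+q+pq+\tfrac12q(q-1),
\]
and $\frac{n-2}2<\tau<n-2$. There are an $n$-manifold $\Sigma$ and a nonempty open subset of $\mathcal A(\Sigma)$ such that the maximal globally hyperbolic development of each of its elements has an incomplete future null infinity. More precisely, the following hold for all large $R_0<R'$.
\begin{enumerate}
\item[(a)] The hypersurface $C_{R_0}$ is regular and future complete. Every generator of $\underline C_{R'}$ crosses it at affine parameter $(R'-R_0)/2+O(1)$.
\item[(b)] Some generator of $\underline C_{R'}$ has total affine length at most $R'/2$.
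\item[(c)] The Kretschmann scalar is unbounded on the part of the development between $\Sigma$ and $\underline C_{R'}$ which lies in the causal past of the points of affine parameter less than $R'/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The data.} Replace the region $r\le5$ of $\Sigma_0$ by the corresponding region of $M$, and call the result $\Sigma$. Put the data $(g^{(\eps)},0)$ on $r\le4$, and interpolate to the data of $\Sigma_0$ in $4\le r\le5$. The error in the constraints is $O(\eps)$. We remove it by (A), on a compact connected domain outside $\{r\le3\}$ which contains the ball without KIDs. This gives an element of $\mathcal A(\Sigma)$ which is $O(\eps)$ close to the data of $\Sigma_0$ outside $\{r\le1\}$. Fix $\eps$ small. All data in a small neighbourhood of this element have the same closeness and are admissible. Take any of them. Part (a) follows from lemma \ref{lem:far} and finite speed of propagation.

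\emph{A solution which reaches infinity.} For small $s$ let $\g^s$ be the metric of theorem \ref{thm:collapse} and proposition \ref{pro:continuation}, with the constant rescaling undone. Let $\mathcal B=\{t\ge t_*+2\rho\}$. We continue $\g^s$ as a solution of reduced equations outside $\mathcal B$.

Choose a spacelike hypersurface which equals $\{t=1\}$ for $r\le2$ and $\Sigma$ for $r\ge8$. Outside $\{r\le\frac13\}$ the data of $\g^s$ on it are $O(\eps)$ close to those of the spacetime of section \ref{sec:exterior}. Cut off the difference in $\frac13\le r\le\frac25$. Then solve in $\mathcal K$, in the wave gauge defined by that spacetime, repeating this cutoff after each of finitely many short time steps so that the difference never reaches the axis. All these cutoffs lie in $\mathcal B$. By Cauchy stability the solution exists in $\mathcal K$, and its data on $\mathcal S$ are $O(\eps)$ close to those of lemma \ref{lem:end} in weighted $H^{m-3}$, uniformly in $s$. Extend them to $R-1\le|x|\le R_1$ with comparable norm, and apply lemma \ref{lem:far}. We keep only the part on and outside the outgoing null hypersurface from $|x|=R_1$, which this last extension does not influence.

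We now have a metric $\g^s$ in which every inextendible past directed causal curve meets $\Sigma$ or $\mathcal B$. The gauge condition propagates by a homogeneous wave equation. So if the causal past of a point avoids $\mathcal B$, that past is vacuum and embeds in the maximal development.

\emph{A visible point of large curvature.} Let $p_s$ be a point of the zero section at time $t_*-Ca(t_*)$, with $C$ a large constant. By \eqref{eq:result}, the metric $a^{-2}\g^s$ is $C^2$ close to $-dt^2+g$ near $p_s$. The zero section is totally geodesic and not flat. So the Kretschmann scalar at $p_s$ is comparable to
\begin{equation}\label{eq:blowup}
a(t_*)^{-4}=(\eps s)^{-4/\nu}.
\end{equation}
Outside $\mathcal B$ the metric is $C^0$ close to the static one. The core has diameter $O(a)$, and away from it $\partial\mathcal B$ expands at about half the speed of light. Hence $\partial\mathcal B\subset I^+(p_s)$. Since $t_*$ is close to $0$, \eqref{eq:visible} shows that a timelike curve joins $p_s$ to an interior point of $\mathcal S$, if $\eps$ was chosen small. The outgoing normal null geodesic from that point meets a generator of $\underline C_{R'}$ at affine parameter $(R'-R)/2+O(1)<R'/2$.

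Let $q_s$ be the first point of this generator in $J^+(p_s)$. Its causal past avoids $\mathcal B$. Otherwise $q_s$ would lie in the open set $I^+(p_s)$, and would not be the first such point. Therefore $p_s$, $q_s$ and the generator up to $q_s$ belong to the maximal development, and $p_s\in J^-(q_s)$ there. Letting $s\to0$ in \eqref{eq:blowup} proves (c).

Suppose finally that all generators of $\underline C_{R'}$ were defined on $[0,R'/2]$. Their union over this interval would be compact. By global hyperbolicity, so would be the intersection of its causal past with $J^+(\Sigma)$. This contradicts (c), and proves (b).
\end{proof}

\appendix

\section{Proof of lemma \ref{lem:spectrum}: the spectrum of the cone}\label{app:spectrum}
\noindent
We first estimate $\cL_Y=\nabla^*\nabla-2\Ro$ on $Y$ by Casimir operators, in the manner of \cite{Sc}. We then pass to the cone by a standard reduction; compare \cite{KS}. Numerical values are limits as $N\to\infty$.

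\subsection{The algebraic terms}
Write $\fm=\fp\oplus\fk$ with $\fp=V\wedge W$ and $\fk=\Lambda^2W$. Jensen's metric is $Q|_\fp+zQ|_\fk$. Tensors on $Y$ are equivariant functions on $\Gamma\backslash G$, and $\nabla_X=X+\Lambda_X$. Here $\Lambda_XX'=c\,[X,X']_\fm$, where
\[
c=\tfrac12\ \text{ on }\fp\times\fp\text{ and }\fk\times\fk,\qquad c=\tfrac z2\ \text{ on }\fp\times\fk,\qquad c=1-\tfrac z2\ \text{ on }\fk\times\fp .
\]
The curvature is $[\Lambda_X,\Lambda_{X'}]-\Lambda_{[X,X']}$, with $\Lambda=\operatorname{ad}$ on $\mathfrak{so}(V)$. Let $a,b$ be indices of $V$, and $i,j,l$ indices of $W$. For frame vectors $e,f$ let $K_{ef}$ be the sectional curvature and $\gamma_{ef}=\sum_{e'}\langle\Lambda_{e'}e,f\rangle^2$. The nonzero values, in units of $1/(2N-4)$, are
\[
\begin{array}{c|cccc}
(e,f)&(ai,bi)&(ai,aj)&(ai,ij)&(ij,il)\\\hline
K_{ef}&1&1-3z/4&z/4&1/(4z)\\
\gamma_{ef}&0&(2-z)^2/(4z)&z/4&1/(4z)
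\end{array}
\]
Hence on vectors $32\Lambda^*\Lambda$ equals $5$ on $\fp$ and $7$ on $\fk$. On $S^2\fm$, decomposed under $O(V)\times O(W)$, we claim the following values.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|cc}
\text{type}&32\Lambda^*\Lambda&32\Ro\\\hline
\text{contraction-free parts of }S^2\fp,\ \fp\otimes\fk,\ S^2\fk&10,\ 12,\ 14&0\\
S_0^2V&9&-3/2\\
V\otimes W&10&0\\
S_0^2W\text{ (twice)}&\mat{10}{-9}{-3}{10}&\mat4{9/2}{3/2}2\\
\text{trivial (twice)}&\mat9{-9}{-6}6&\mat{5/2}{9/2}34
\end{array}
\]

Both $\Ro$ and the cross term $Ch=\sum_eh(\Lambda_e\cdot,\Lambda_e\cdot)$, which enters $\Lambda^*\Lambda$ as $-2C$, are sums of boundedly many index permutations and contractions with coefficients $O(1/N)$. So they are $O(1/N)$ on tensors whose contractions all vanish. This gives the first line.

On tensors which are diagonal in the frame,
\[
(\Ro h)_e=\sum_fK_{ef}h_f,\qquad(\Lambda^*\Lambda h)_e=2\sum_f\gamma_{ef}(h_e-h_f).
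\]
The second, fourth and fifth lines follow by inserting for $(h_{ai},h_{ij})$ the values $(u_a,0)$, $(xu_i,y(u_i+u_j))$ and $(x,y)$, where $u$ has sum zero. The matrices act on $(x,y)$.

For the third line fix $a,i$ and take $h(e_{aj},e_{ij})=1$ for all $j\neq i$. In the units above, each further index $l$ contributes $(2-z)/4+(1-z)/4$ to $\Ro$, and $(2-z)/(4z)$ to $C$. At $z=3/2$ this gives $\Ro=0$ and $C=1/32$.

\subsection{The spectrum of the link}
On $G$-invariant tensors, $\cL_Y=\Lambda^*\Lambda-2\Ro$, and only types without an index in $V$ occur. The eigenvalues of $32\cL_Y$ on them are
\begin{equation}\label{eq:eigen}
14;\qquad4\pm4\sqrt7\ \text{ on }S_0^2W;\qquad16\text{ and }-14\ \text{ on the trivial type}.
\end{equation}
The last belongs to the metric itself. The space of $\Gamma'$-invariants in $S_0^2W$ is one dimensional. So $4-4\sqrt7$ is a simple eigenvalue on $Y$. Its eigentensor is trace-free and of the form \eqref{eq:ansatz}. It is divergence-free, because no nonzero vector of $\fm$ is fixed by $SO(V)\times SO(W')$.

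The other tensors on $Y$ belong to nontrivial representations of $G$ with a $\Gamma$-fixed vector. Let $(\lambda_i)$ be the highest weight of one. Since $-I\in\Gamma$, the sum $\sum|\lambda_i|$ is even. It is not $2$, since $\Gamma$ is absolutely irreducible. The Casimir value $\sum\lambda_i(\lambda_i+N-2i)/(2N-4)$ increases with each $|\lambda_i|$, so it is at least $2-o(1)$. Let $\mathrm{Cas}_V$ be the Casimir operator of $\mathfrak{so}(V)$, with respect to $Q$, on the fibre. Using $|A+A'|^2\ge\frac12|A|^2-|A'|^2$ we obtain, on these representations,
\[
\nabla^*\nabla\ge\frac1{2z}(2-\mathrm{Cas}_V)-\Lambda^*\Lambda-o(1).
\]
On two-tensors $\mathrm{Cas}_V\le\frac14$. By the table, $32(\Lambda^*\Lambda+2\Ro)$ is at most $18$ on the types with $\mathrm{Cas}_V=0$, and at most $12$ on the others. Thus $32\cL_Y\ge\frac{10}3-o(1)$ there. In the same way $32\nabla^*\nabla\ge13-o(1)$ on non-invariant one-forms, and $32\nabla^*\nabla\ge42$ on nonconstant functions, where the factor $\frac12$ is not needed. Invariant one-forms lie in $\fk$ and are Killing.

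\subsection{Passage to the cone}
An eigenvalue $\mu$ of $32\cL_Y$ on trace-free divergence-free tensors gives solutions on the cone of the orders determined by
\[
\alpha(\alpha+n-2)=(n-2)\mu/(7+o(1)).
\]
The same relation holds, up to $O(1)$, for functions and for divergence-free one-forms tangent to $Y$. The eigenvalue $4-4\sqrt7$ gives $\nu$ and $h_0$. For all other trace-free divergence-free tensors the larger root exceeds $\frac14$. For nonconstant functions it exceeds $3$, and for non-invariant one-forms it exceeds $\frac32$.

Since $\nabla^*\nabla$ has a nonnegative tangential part, no harmonic function or one-form on the cone has an order with real part in $(2-n,0)$. Let $X=r\partial_r$. Suppose $\omega$ is a divergence-free harmonic one-form, of an order with real part in $[1-\frac n2,\frac54]$. Then $\omega(X)$ is harmonic, hence constant. The constant is zero because the flux of $\omega$ does not depend on $r$. So $\omega$ is tangent to $Y$. By the above it is Killing, and has order one unless it vanishes.

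Now let $k$ be as in the lemma. The component $k_{00}$ is harmonic, hence constant. The one-form $k_{0i}$ is harmonic. Its divergence has negative order and vanishes, so $k_{0i}=0$. The divergence of the spatial part vanishes for the same reason, and its trace is constant. Subtract a multiple of $g_C$ to remove the trace. Then $\omega=k(X,\cdot)$ is harmonic and divergence-free, hence Killing. The vector field dual to $k(\omega^\sharp,\cdot)$ is thus divergence-free, while its flux $r^{-1}\int|\omega|^2$ is proportional to $r^n$. So $\omega=0$. Therefore $k$ is tangent to $Y$, trace-free and divergence-free, and it is a multiple of $r^{-\nu}h_0$. \qed

\section{Proof of proposition \ref{pro:existence}: the Ricci-flat metric}\label{app:existence}
\noindent
The Ricci eigenvalues $r_i$ of an orbit of \eqref{eq:ansatz} are given by
\begin{equation}\label{eq:ricci}
\begin{aligned}
4(N-2)r_1&=\frac{2(p-1)}{x_1}+q\,\frac{x_1^2-(x_2-x_3)^2}{x_1x_2x_3},\\
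4(N-2)r_2&=p\,\frac{x_2^2-(x_1-x_3)^2}{x_1x_2x_3}+(q-1)\frac{2x_2-x_4}{x_2^2},\\
4(N-2)r_3&=\frac{2(p-1)}{x_3}+(q-1)\frac{2x_3-x_4}{x_3^2}+\frac{x_3^2-(x_1-x_2)^2}{x_1x_2x_3},\\
4(N-2)r_4&=\frac{q-2}{x_4}+\frac{px_4}{x_3^2}+\frac{x_4}{x_2^2}.
\end{aligned}
\end{equation}
We have to solve $S_i'+HS_i=r_i$. For a metric which is smooth at the zero section, the remaining equation $H'=-|S|^2$ follows from the Bianchi identity \cite{EW}. In this appendix constants are independent of $N$, and
\[
u=x_1/x_3,\qquad v=(x_2-x_3)/x_1,\qquad z=x_4/x_3 .
\]
Fix a small compact neighbourhood $\mathcal R$ of $[0,1]\times[0,\frac12]\times\{\frac32\}$ in $\{u\ge0\}$. On $\mathcal R$ the quantities $x_ir_i$ are smooth positive functions of $(u,v,z)$, with smooth positive limits as $N\to\infty$.

\subsection{The limiting flow}
Consider the backward Ricci flow $dx_i/dT=2x_3x_ir_i$ at $N=\infty$. It defines a smooth vector field $\mathcal F$ on $\mathcal R$, with $dz/dT=\frac12(z-\frac12)(z-\frac32)$. In the plane $z=\frac32$ we have
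\begin{gather*}
16(1+uv)\frac{du}{dT}=4+4uv-7u+u^2(6-7v-6v^2),\\
16\frac{dv}{dT}\Big|_{v=0}=-2,\qquad16\frac{dv}{dT}\Big|_{v=1/2}=\frac{3(1-u)}{1+u/2}.
\end{gather*}
The right side of the first equation is concave in $v$. It equals $6u^2-7u+4>0$ at $v=0$, and $(1-u)(4-u)$ at $v=\frac12$. So it is positive on $[0,1]\times[0,\frac12]$, except at Jensen's point $(1,\frac12)$.

At that point the linearisation, in the variables $\log u$ and $\log(1+uv)$, is $\frac1{32}\mat2{-18}{-6}6$. Hence it is a hyperbolic zero of $\mathcal F$ with a one dimensional stable manifold. The stable direction has $d(uv)/du=(2\sqrt7-1)/6>\frac12$, so one branch enters the rectangle $0<u<1$, $0<v<\frac12$. Backwards in $T$ this branch cannot leave through $v=0$ or $v=\frac12$. It therefore reaches $u=0$ transversally in finite time, at a point $(0,v_*,\frac32)$.

\subsection{Solutions issuing from the zero section}
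Put $D=\ell\partial_\ell$ and
\[
x_1=\frac{\ell^2e^{\ell^2\psi_1}}{2(N-2)},\qquad x_2=x_3e^{\ell^2\psi_2},\qquad x_3=e^{\ell^2\psi_3},\qquad x_4=z_0e^{\ell^2\psi_4}.
\]
Up to $\ell^2$ times analytic functions of $(\ell^2,\psi,D\psi)$, the equations are
\begin{gather*}
D(D+p+3)\psi_2=0,\qquad(D+2)(D+p+1)\psi_{3,4}=\text{an affine function of }\psi_2,\\
\big((D+2)(D+2p+1)+2p-2\big)\psi_1=\text{a linear combination of }(D+2)\psi_{2,3,4}.
\end{gather*}
This triangular system has no positive exponent, and $\psi_2(0)$ is free. A contraction in the space of power series in $\ell^2$ gives a solution for every initial point $(0,v_0,z_0)\in\mathcal R$, depending continuously on it. The metric is smooth at the zero section, since $x_2-x_3$ is $\ell^2$ times an even function. All coefficients are polynomially bounded in $N$. So, for some $C$, the solution exists up to $\ell=N^{-C}$ and has moved by $O(1/N)$ in $\mathcal R$ by then.

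Let $y_i=HS_i$, and let a dot denote $H\partial_\ell$. Then
\[
\dot x_i=2x_iy_i,\qquad\dot y_i=H^2(r_i-y_i)-|S|^2y_i,\qquad H^2=\sum d_iy_i .
\]
Put $w_i=y_i/r_i$, $\kappa=x_1H^2$ and $m_i=\kappa(1-w_i)$. Suppose the solution is in $\mathcal R$ and $|w_i-1|\le\frac12$. Then $\kappa\ge cN$, and both $|S|^2$ and $\dot r_i/r_i$ are $O(1/x_1)$. Hence $x_1\dot w_i=m_i+O(1)$ and
\[
x_1\dot m_i=-\kappa\,(m_i+O(1))+O(1+\max_j|m_j|)\,m_i .
\]
At $\ell=0$ we have $w_1=p/(p-1)$, $w_i=p/(p+1)$ for $i\ge2$, and $m_i=O(1)$. For large $N$, $\max|m_i|$ therefore cannot reach a suitable large constant. As long as the solution is in $\mathcal R$, we conclude that
\begin{equation}\label{eq:slow}
y_i=r_i(1+O(1/N)),\qquad|\dot y_i|\le Cy_i/x_1 .
\end{equation}
In the time $dT=d\ell/(x_3H)$ this gives
\[
\frac d{dT}(u,v,z)=\mathcal F+O\Big(\frac1{Nu}\Big).
\]
Since $du/dT\ge c>0$ for small $u$, the error accumulated between $\ell=N^{-C}$ and a fixed time is $O(N^{-1}\log N)$.

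\subsection{The complete solution}
Choose a small cylinder around Jensen's point, adapted to the stable and unstable directions, which $\mathcal F$ enters strictly through the ends and leaves strictly through the side. Choose a small disc of initial points centred at $(v_*,\frac32)$, all of whose $\mathcal F$-orbits lie inside the cylinder at some fixed time. The orbits from its boundary later leave through the side, and their exit points wind once around the stable manifold. For large $N$ the true solutions have the same properties. If all of them left the cylinder, the exit map would extend a circle map of degree $\pm1$ over the disc. So one solution stays in the cylinder forever, and it defines a complete metric.

For this solution $\varrho=\mathcal V^{1/(n-1)}$ satisfies
\[
\varrho''=-\frac{\varrho}{n-1}\Big|S-\frac H{n-1}I\Big|^2,
\]
and $\varrho'$ has a positive lower bound by \eqref{eq:slow}. The scale invariant variables $(x_i/\varrho^2,\varrho S_i)$ eventually stay in a compact set. By LaSalle's principle their limit set consists of umbilic solutions, which are cones over Einstein metrics. For large $N$ the only Einstein metric in the cylinder is Jensen's, since the zero of $\mathcal F$ is nondegenerate. Hence $g$ is asymptotic to $g_C$.

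The variables $(x_i/r^2,rS_i)$ obey an autonomous analytic system in $\log r$, with one constraint. On the constraint surface the linearisation at the cone has seven exponents. One is $-n$, which comes from the constant of integration in the definition of $r$. The other six are the orders belonging to the eigenvalues $4\pm4\sqrt7$ and $16$ in \eqref{eq:eigen}. So the fixed point is hyperbolic, and $-\nu$ is its only exponent in $[3-n,0]$. Iterating the variation of constants formula gives \eqref{eq:expansion}.

\subsection{The curvature bounds}
Scale so that $x_3=1$ at the point considered. By \eqref{eq:slow},
\[
S_1\asymp\frac1{uH},\qquad S_i\asymp\frac1H\ \ (i\ge2),\qquad H^2|S|^2\asymp N^2+\frac N{u^2}.
\]
The logarithmic $\ell$-derivatives of $x_i$, $r_i$, $y_i$ and $H$ are $O(S_1)$, and so is $v'$. This proves \eqref{eq:convex}. From $S_i'=r_i-y_i$ we also get $|S_i''|\le CHS_1S_i$.

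The standard frame is radially parallel. In it, the intrinsic curvature of an orbit has $O(N^4)$ nonzero components of size $O(1/N)$, and $O(N^3)$ components involving the index $0$, of size $O(1/(Nu))$. The Gauss equation adds $S\wedge S$, and the radial curvatures are $-S_i'-S_i^2$. There are $O(N^3)$ Codazzi components, which belong to triples of frame vectors spanning a copy of $\mathfrak{so}(3)$. Each is a sum of two terms of the form
\[
\pm\frac{x_i+x_k-x_j}{2\sqrt{2(N-2)x_ix_jx_k}}\,(S_i-S_k)=O\Big(\frac1{H\sqrt{Nu}}\Big),
\]
where we used $x_2-x_3=O(u)$. Summing squares, we obtain
\[
|\Rm|\le CH|S|,\qquad|\nabla_\ell\Rm|\le CS_1H|S| .
\]
Here $|S|=o(H)$ and $S_1\le|S|/\sqrt p$. Finally, the matrix $R(\partial_\ell,e)$ has at most one nonzero entry in each row. Hence
\[
\sum_eS_e^{-1}\|R(\partial_\ell,e)\|_{\mathrm{op}}^2\le C\Big(\frac N{uH}+HS_1^2\Big)\le CN^{-1/2}H|S|^2 .
\]
This proves \eqref{eq:curv}. \qed

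\end{document}
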